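\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\PP}{\mathbb P}
\newcommand{\ID}{\mathbf 1}
\newcommand{\cA}{\mathcal A}
\newcommand{\cG}{\mathcal G}
\newcommand{\cM}{\mathcal M}
\newcommand{\cY}{\mathcal Y}
\newcommand{\ii}{\mathrm i}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\td}{tr.deg}
\renewcommand{\qedsymbol}{$\bigtriangleup$}
\theoremstyle{definition}
\newtheorem{df}{Definition}
\newtheorem{rmk}[df]{Remark}
\theoremstyle{plain}
\newtheorem{lm}[df]{Lemma}
\newtheorem{thm}[df]{Theorem}
\newtheorem{prop}[df]{Proposition}
\newtheorem{cor}[df]{Corollary}

\begin{document}
\title{\bf Transcendence and algebraic independence of the solutions of the Garnier systems.}
\author{Claude}
\date{Autonomous unpublished manuscript}
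\maketitle

\begin{abstract}
We determine the classical solutions of the Garnier system $\cG_n$ for every $n$ and all values of the parameters: a solution is classical if and only if its monodromy is reducible or has a finite braid group orbit. This proves a conjecture of Mazzocco. A non-algebraic solution whose monodromy is not reducible, smaller or dihedral has transcendence degree $2n$, even as a function of a single variable, and over any larger differential field its transcendence degree is $0$ or $2n$. For $n\geq2$, any number of such solutions are algebraically independent unless two of them have the same projective monodromy. The only exception occurs for $n=2$, between integer and half-integer parameters.
\end{abstract}

\section{Introduction.}

Fix $n\geq1$ and complex numbers $\theta_1,\dots,\theta_{n+2},\theta_\infty$, and put $u_{n+1}=0$, $u_{n+2}=1$. The {\it Garnier system} $\cG_n$ consists of the equations
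$$
\frac{\partial\nu_j}{\partial u_i}=\frac{\partial\mathcal K_i}{\partial\rho_j},\qquad
\frac{\partial\rho_j}{\partial u_i}=-\frac{\partial\mathcal K_i}{\partial\nu_j},\qquad i,j=1,\dots,n,
$$
$$
\mathcal K_i=-\frac{\Lambda(u_i)}{\Pi'(u_i)}\sum_{k=1}^n\frac{\Pi(\nu_k)}{(\nu_k-u_i)\Lambda'(\nu_k)}
\Big\{\rho_k^2-\sum_{l=1}^{n+2}\frac{\theta_l-\delta_{il}}{\nu_k-u_l}\rho_k+\frac{\kappa}{\nu_k(\nu_k-1)}\Big\}.
$$
Here $\Lambda(u)=\prod_k(u-\nu_k)$, $\Pi(u)=\prod_l(u-u_l)$ and $4\kappa=(\sum_{l=1}^{n+2}\theta_l-1)^2-(\theta_\infty-1)^2$. The case $n=1$ is the Painlev\'e VI equation. A {\it solution} will be holomorphic on a polydisc on which the points $u_l,\nu_k$ are all distinct. Replacing $\theta_\infty$ by $2-\theta_\infty$ if necessary, we assume $\theta_\infty\ne0$.

Every solution describes an isomonodromic family of Fuchsian systems
\begin{equation}\label{fuchs}
\frac{d\Phi}{d\lambda}=\sum_{k=1}^{n+2}\frac{\cA_k}{\lambda-u_k}\Phi,\qquad
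\cA_\infty:=-\sum_k\cA_k=\tfrac12\diag(\theta_\infty,-\theta_\infty),
\end{equation}
where $\cA_k$ has eigenvalues $\pm\theta_k/2$. Let $M_1,\dots,M_{n+2},M_\infty\in SL_2(\C)$ be the monodromy matrices. The pure braid group acts on such tuples, taken up to simultaneous conjugation, and we speak of the {\it braid orbit} of a solution. We call a pole {\it essential} if its matrix is not $\pm\ID$. As in \cite{Maz}, the monodromy is {\it smaller} if some pole is not essential, and {\it generic} if it is neither reducible nor smaller. It is {\it dihedral} if it is irreducible and preserves a pair of lines.

The following definition contains all the operations of Umemura \cite{Um} that are allowed in \cite{Maz}.

\begin{df}\label{classic}
A function of $t$ is {\it classical} if it lies in the last term of a tower $\C(t)=L_0\subset\dots\subset L_q$ of differential fields of meromorphic functions in which each $L_{j+1}$
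\begin{description}
\item[i)] has transcendence degree at most $1$ over $L_j$, or
\item[ii)] is generated by a fundamental matrix of a linear system over $L_j$, or
\item[iii)] is generated by the coordinates of the image of a vector in $L_j^g$ in an abelian variety $\C^g/\mathrm{lattice}$.
\end{description}
A solution of $\cG_n$ is {\it classical} if its components are classical in each $u_i$ for all fixed values of the other variables.
\end{df}

Mazzocco \cite{Maz} showed that solutions with reducible monodromy are classical, by relating them to the Lauricella solutions of Okamoto and Kimura \cite{OK}. She also showed that solutions with smaller monodromy come from Garnier systems in fewer variables. She conjectured that a solution with generic monodromy is either algebraic or non-classical, and deduced this for $n=1$ from Watanabe's theorem \cite{Wat}. Since then the algebraic solutions have been matched with finite braid orbits by Cousin \cite{Cou}, and the classification of these orbits has been completed by Lam, Landesman and Litt \cite{LLL} and by Bronstein and Maret \cite{BM}. To our knowledge the conjecture itself has remained open for every $n\ge2$. We prove it, as part of the following classification.

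\begin{thm}\label{thmclass}
For all $n$ and all parameters, a solution of $\cG_n$ is classical if and only if its monodromy is reducible or its braid orbit is finite. A solution with generic monodromy is classical if and only if it is algebraic.
\end{thm}

\begin{cor}\label{cor}
Let $n\ge4$. Suppose that none of the $n+3$ parameters is an integer, at most one is in $\frac12+\Z$, at least one is not rational, and no sum $\pm\theta_1\pm\dots\pm\theta_\infty$ is an even integer. Then $\cG_n$ has no classical solution.
\end{cor}

It is also suggested in \cite{Maz} that the solutions should become more transcendental as $n$ grows. The next theorem gives the exact degree of transcendence.

\begin{thm}\label{thmmin}
Consider a solution with irreducible monodromy and infinite braid orbit. If the monodromy is not dihedral, put $d=2N-6$, where $N$ is the number of essential poles, and let $u_i$, $i\le n$, be one of these poles. If it is dihedral, put $d=N'-2$, where $N'$ is the number of poles whose matrices exchange the two lines, and let $u_i$, $i\le n$, be one of those. Fix arbitrary values of the other variables, write $t=u_i$, and let $F=\C(t,\nu,\rho)$.

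Then $F$ has a differential subfield $F_0$ of transcendence degree $d$ over $\C(t)$ such that
\begin{equation}\label{minimal}
\td KF_0/K\in\{0,d\}
\end{equation}
for every differential field $K\supset\C(t)$ lying with $F_0$ in a common differential field. If the monodromy is not smaller, $F$ is algebraic over $F_0$.
\end{thm}

\begin{rmk}
Take a non-algebraic solution with generic, non-dihedral monodromy. Then $d=2n$, so the $2n$ components are algebraically independent. Taking for $K$ the differential field generated by one component, we see that none of them satisfies an algebraic differential equation in $u_i$ of order less than $2n$. The solution also stays out of reach if Definition \ref{classic} is enlarged by substitution into solutions of $\cG_1,\dots,\cG_{n-1}$ (Lemma \ref{tower}).
\end{rmk}

Our last result concerns several solutions at once. Two monodromy tuples are {\it projectively conjugate} if $M'_k=\pm GM_kG^{-1}$ for all $k$, with one matrix $G$ and arbitrary signs. Solutions with projectively conjugate generic monodromies are algebraic over each other (Lemma \ref{leaf}).

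\begin{thm}\label{thmind}
Let $n\ge2$. Consider $k$ non-algebraic solutions of $\cG_n$ on the same polydisc, possibly with different parameters, whose monodromies are generic, non-dihedral and pairwise not projectively conjugate. If $n=2$, exclude the case in which one solution has all parameters in $\Z$ and another has all parameters in $\frac12+\Z$. Then the $2nk$ components are algebraically independent over $\C(u_i)$, for every $i$ and all fixed values of the other variables. In particular they are algebraically independent over $\C(u_1,\dots,u_n)$.
\end{thm}

The exception for $n=2$ does occur (Remark \ref{exception}). For the Painlev\'e equations, property (\ref{minimal}) and algebraic independence are studied in \cite{Wat,NP,FN}. The dihedral case of (\ref{minimal}) is a counterpart of the minimality of Manin kernels \cite{Hr}, which we do not use.

The closest earlier work in method is that of Cantat and Loray \cite{CL}, who derived the irreducibility of Painlev\'e VI from the dynamics of Dehn twists on cubic surfaces. From them, and from Goldman and Xia \cite{GX}, we take the idea of approximating a twist flow by powers of a Dehn twist. The use of invariant varieties of jets goes back to Malgrange and Casale \cite{Mal,Cas}. For more poles, closures of braid orbits are studied in \cite{GT,BFM,CoL}. Those results concern the usual topology or the Zariski topology defined by traces. The differential equation sees a different algebraic structure, because the Riemann--Hilbert map is transcendental.

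Section 2 collects background. In Section 3 we classify the varieties invariant under the motion of a single pole. Theorems \ref{thmclass} and \ref{thmmin} are proved in Section 4. The main point there is that a failure of (\ref{minimal}) would make the logarithm of a monodromy eigenvalue an algebraic function of the connection. Theorem \ref{thmind} is proved in Section 5.

\section{Isomonodromic deformations and the braid group}

This section fixes notation and recalls known facts. A {\it general} point of a variety is a point outside a countable union of proper analytic subsets.

\subsection{Monodromy data and moduli of connections}

Let $N\geq4$. We keep the points $p_1,\dots,p_{N-1}\in\PP^1$ fixed and let $p_0=t$ move in their complement $U$. Given $\tau_0,\dots,\tau_{N-1}\in\C$, let $X$ be the set of conjugacy classes of irreducible tuples in $SL_2(\C)$ with
$$
M_0M_1\cdots M_{N-1}=\ID,\qquad \tr M_j=\tau_j,\qquad M_j\ne\pm\ID .
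$$
Choose local exponents compatible with the $\tau_j$, the two exponents at $p_j$ being equal if $\tau_j=\pm2$. Let $\cM\to U$ be the moduli space of irreducible logarithmic connections of rank two with these exponents and with non-scalar residues. We use the following results of Inaba, Iwasaki and Saito (see \cite{IIS} and \cite[Sections 1 and 2]{In}).

\begin{thm}\label{RH}
The family $\cM\to U$ is smooth and quasi-projective, with irreducible fibres $\cM_t$ of dimension $2N-6$. The monodromy map $\cM_t\to X$ is biholomorphic. The isomonodromic families are the integral curves of an algebraic vector field $v$ on $\cM$ which lifts $\partial/\partial t$.
\end{thm}

Thus paths in $U$ lift to the leaves of $v$. The holonomy is the action on $X$ of the point-pushing group $\Gamma=\pi_1(U)$, a normal subgroup of the pure mapping class group of the punctured sphere \cite{FM}. Braid orbits are the orbits of the latter group. An irreducible closed subvariety $V\subset\cM$ tangent to $v$ is analytically locally trivial over $U$. Its fibre is $\Gamma$-invariant, and $\Gamma$ permutes the components of the fibre transitively. The same holds in fibre products of such moduli spaces.

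\subsection{From solutions to leaves}

We recall from \cite[Chapter 3]{IKSY} and \cite[Section 2]{Maz} how a solution is tied to (\ref{fuchs}). The connection $d-\sum\cA_k\,d\log(\lambda-u_k)$ is flat. Up to diagonal conjugation, the $\cA_k$ are rational in $(u,\nu,\rho)$. Conversely, the $\nu_j$ are the zeros of the $(1,2)$ entry of the matrix in (\ref{fuchs}), and $\rho_j=\sum_k((\cA_k)_{11}+\theta_k/2)/(\nu_j-u_k)$.

\begin{lm}\label{leaf}
Consider a solution with irreducible monodromy and $N\ge4$ essential poles, one of which is $t=u_i$. Fix the other variables and put $F=\C(t,\nu,\rho)$. The matrices of the essential poles define, up to signs, a point of $X$ and hence a leaf of $v$. The coordinates of this leaf generate a differential subfield $F_0$ of $F$. If all poles are essential, $F$ is algebraic over $F_0$.
\end{lm}

\begin{proof}
An elementary transformation along an eigenline of a non-scalar residue shifts one exponent by $1$. It does not enlarge the field of definition of the connection, since the eigenvalue is a complex number. The same is true of a twist by a rank one connection with exponents in $\frac12\Z$. At an inessential pole we apply elementary transformations until the residue is scalar, and then remove the pole by a twist. At the essential poles we reach the chosen exponents in the same way. This gives an $F$-point of $\cM$ with constant monodromy, which is the leaf.

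If all poles are essential, all the residues met are non-scalar, so each step can be undone by steps of the same kind. Hence (\ref{fuchs}) is defined over the algebraic closure of $F_0$, up to conjugation. Diagonalising $\cA_\infty$ recovers $(\nu,\rho)$.
\end{proof}

\subsection{Arcs and twist flows}

An {\it arc} is an isotopy class of simple arcs from $p_0$ to another pole. For an arc $\alpha$, let $f_\alpha:X\to\C$ be the trace along the curve surrounding $\alpha$. The Dehn twist $T_\alpha$ about this curve pushes $p_0$ around the other end of $\alpha$, so $T_\alpha\in\Gamma$.

A {\it basis} is a system of generating loops given by disjoint paths to $p_0$ and to the other poles in some order. We number the poles accordingly. A basis contains arcs $\alpha_1,\dots,\alpha_{N-1}$ with $f_j:=f_{\alpha_j}=\tr M_0M_j$. Every arc belongs to a basis. Up to conjugation, any two bases are joined by the Hurwitz moves $(M_j,M_{j+1})\mapsto(M_jM_{j+1}M_j^{-1},M_j)$, $j\ge1$, and their inverses. Each move changes only one arc.

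Where $f_i\ne\pm2$, write $M_0M_i=\exp(\ell_i\sigma)$ with $\sigma$ of eigenvalues $\pm1$, so that $f_i=2\cosh\ell_i$. The {\it twist flow} $\varphi_s$ of $\alpha_i$ fixes $M_0$ and $M_i$. It conjugates $M_j$ by $e^{s\sigma}$ for $j>i$, and by $M_0^{-1}e^{s\sigma}M_0$ for $0<j<i$. It has period $\pi\ii$ and preserves $\ell_i$. With a suitable orientation,
$$
T_{\alpha_i}(m)=\varphi_{\ell_i(m)}(m).
$$
We denote its vector field by $H_i$, and write $\ell_\alpha,H_\alpha$ for an arbitrary arc. Other branches give $(\pm\ell_\alpha+2\pi\ii k,\pm H_\alpha)$, $k\in\Z$.

The manifold $X$ is holomorphic symplectic. By Goldman's formula \cite{Go,GHJW}, the Hamiltonian field of the trace along a simple closed curve is, up to a constant factor, the infinitesimal conjugation of the matrices on one side of the curve by the traceless part of the monodromy of the curve. So $H_\alpha$ is, up to a fixed factor, the Hamiltonian field of $\ell_\alpha$. In particular $H_\alpha\ell_\beta=-H_\beta\ell_\alpha$.

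For distinct $i,j\ge1$ we use the following notation throughout. Put $(A,B,C)=(M_0,M_i,M_j)$, with traces $a,b,c$. Put $P=AB$ if $i<j$ and $P=BA$ if $i>j$, and
$$
x=f_i,\qquad y=f_j,\qquad z=\tr BC,\qquad w=\tr PC .
$$
The function $w$ is symmetric in $i,j$ and is preserved by both flows. In a frame with $P=\diag(e^{\ell_i},e^{-\ell_i})$ we have
\begin{equation}\label{entries}
b=A_{11}e^{-\ell_i}+A_{22}e^{\ell_i},\qquad w=C_{11}e^{\ell_i}+C_{22}e^{-\ell_i}.
\end{equation}
Together with $a$ and $c$, this determines the diagonals of $A$ and $C$. Setting $\Delta(a,b,x)=x^2-abx+a^2+b^2-4$, we get
$$
A_{12}A_{21}=-\frac{\Delta(a,b,x)}{x^2-4},\qquad C_{12}C_{21}=-\frac{\Delta(c,w,x)}{x^2-4}.
$$
So for all but finitely many values of $x$ we have $A_{12}A_{21}\neq0$, and the pair $(A,B)$ is irreducible. Along the flow of $H_i$,
\begin{equation}\label{flow}
y(s)=y_0+y_+e^{2s}+y_-e^{-2s},\qquad y_+=A_{21}C_{12},\quad y_-=A_{12}C_{21},
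\end{equation}
where
\begin{equation}\label{coeff}
y_0=\frac{(aw+bc)x-2(ac+bw)}{x^2-4},\qquad
y_+y_-=\frac{\Delta(a,b,x)\Delta(c,w,x)}{(x^2-4)^2}.
\end{equation}
The functions $\tr(AP^kCP^{-k})$, $k\in\Z$, are the trace functions of the images of $\alpha_j$ under the powers of $T_{\alpha_i}$. In particular, for $i<j$, both
\begin{equation}\label{fricke}
\begin{aligned}
\tr(ABCB^{-1})&=bw-xz+ac-y,\\
\tr(AC^{-1}BC)&=cw-yz+ab-x
\end{aligned}
\end{equation}
are of the form $f_\alpha$.

\subsection{Dihedral monodromy}

Let $J$ be a non-empty set of poles of even cardinality $2g+2$. Let $D_J\subset X$ consist of the tuples which, in some frame, are antidiagonal at the poles in $J$ and diagonal at the others. If $D_J$ is not empty, it is the fixed locus of the involution that changes the sign of $M_j$ for $j\in J$. On $\cM$ this involution is a twist followed by elementary transformations. So $D_J$ is braid invariant, is algebraic in the traces, and is the fibre of a closed algebraic subset of $\cM$ tangent to $v$.

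A tuple in two different sets $D_J$ generates a finite group. Indeed its image in $PGL_2$ centralises two distinct commuting involutions.

Suppose $p_0\in J$, and let $j_1<\dots<j_{2g+1}$ be the other indices in $J$. Locally on $D_J$ we can keep $M_0$ and the diagonal matrices constant, and write $M_0M_j=\diag(e^{\ell_j},e^{-\ell_j})$ for $j=j_1,\dots,j_{2g+1}$. The product relation says that $\sum_h(-1)^h\ell_{j_h}$ is constant. Hence $\dim D_J=2g$. By the definition of the flows,
\begin{equation}\label{dihedral}
H_j\ell_k=2\,\mathrm{sign}(j-k),\qquad j,k\in\{j_1,\dots,j_{2g+1}\}.
\end{equation}

\section{Invariant varieties}

\begin{df}
An {\it invariant variety} is an irreducible closed subvariety $Z\subset X$ of positive dimension which is stable under a subgroup of finite index of $\Gamma$. It may be algebraic either for the structure given by the traces or for that of some $\cM_t$. An arc $\alpha$ is {\it live} if $f_\alpha$ is not constant on $Z$.

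We call $Z$ {\it transitive} if there is a finite set of at least two live arcs such that, at a general point of $Z$:
\begin{description}
\item[i)] the $H_\alpha$ span $TZ$ and the $df_\alpha$ span $T^*Z$;
\item[ii)] the graph in which two of these arcs are joined when they lie in a common basis and $H_\alpha f_\beta\ne0$ is connected.
\end{description}
\end{df}

\subsection{The closure of a Dehn twist}

For a fixed $e$, let $J^q(Z)$ be the bundle of $q$-jets of $e$-dimensional submanifolds of the smooth locus of $Z$.

\begin{lm}\label{twist}
Let $Z$ be an invariant variety and $\alpha$ a live arc.
\begin{description}
\item[i)] $H_\alpha$ is tangent to $Z$.
\item[ii)] Let $R\subset J^q(Z)$ be an irreducible closed algebraic subvariety which dominates $Z$ and is stable under a subgroup of finite index of $\Gamma$. Then the prolongations of $H_\alpha$ and of $\ell_\alpha H_\alpha$ are tangent to $R$.
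\end{description}
\end{lm}

\begin{proof}
We drop the index $\alpha$. Call a point {\it irrational} if $\ell\in\pi\ii(\R\setminus\Q)$ there. Bounded holomorphic functions on a smooth connected quasi-projective variety are constant, and $\C\setminus[-1,1]$ is biholomorphic to a bounded domain. So $f$ takes a value in $(-2,2)$ on the smooth locus of $Z$. The irrational points are then dense in a piece of real hypersurface, and so they lie in no proper analytic subset. The same holds on $R$. It is therefore enough to prove tangency at irrational smooth points.

Let $m_0$ be an irrational smooth point of $Z$ and $\ell_0=\ell(m_0)$. For any $p\geq1$, the orbit of $m_0$ under $T^p$ is dense in the circle $\varphi_{\ii\R}(m_0)$. This proves i).

For ii), let $\xi\in R$ lie over $m_0$, and let $T^p$ preserve $R$. Consider the germs of automorphisms of $Z$
$$
\psi_{s,h}(m)=\varphi_{s+h(\ell(m)-\ell_0)}(m),\qquad\hbox{so that}\quad T^k=\psi_{k\ell_0,k}.
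$$
A jet is an ideal in the local ring truncated at order $q$, so it has Pl\"ucker coordinates. As $\ell-\ell_0$ vanishes at $m_0$, Taylor's formula shows that the Pl\"ucker coordinates of $\psi_{s,h}\xi$ are polynomials in $h$, with coefficients holomorphic in $s$ near $0$. Substitute them into a homogeneous local equation of $R$. We obtain a function $E(s,h)=\sum_{l=0}^DE_l(s)h^l$ which vanishes whenever $h\in p\Z$ and $s\equiv h\ell_0$ modulo $\pi\ii$.

Every small $s\in\ii\R$ is a limit of such values with $h\to\infty$. Dividing by $h^D$ gives $E_D(s)=0$, hence $E_D\equiv0$, and by descent $E\equiv0$. Thus $\psi_{s,h}\xi\in R$ for small $s$ and all $h$. Differentiating in $s$ and in $h$ at the origin proves ii).
\end{proof}

\subsection{Classification}

\begin{thm}\label{invariant}
Let $Z$ be an invariant variety.
\begin{description}
\item[a)] If $Z$ lies in no $D_J$, then $Z=X$, all arcs are live, and $H_if_j\not\equiv0$ for all $i\ne j$ in every basis.
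\item[b)] If $Z\subset D_J$ and $p_0\in J$, then $\dim Z=|J|-2$.
\end{description}
In both cases $Z$ is transitive.
\end{thm}

\begin{proof}
We begin with b). Since $\dim Z>0$, one of the arcs $\alpha_{j_h}$ is live. By Lemma \ref{twist} and (\ref{dihedral}) they all are, and their fields are tangent to $Z$. The skew matrix (\ref{dihedral}) has size $2g+1$ and rank $2g$, and its off-diagonal entries are non-zero. So $\dim Z=2g$ and $Z$ is transitive.

We prove a) in three steps.

\medskip\noindent{\it Step 1: some arc is live.}
Suppose not. Take a non-constant holomorphic disc in $Z$ through a non-dihedral point, and represent it by matrices with $A=M_0$ constant. By (\ref{fricke}), $bw-xz$ and $cw-yz$ are constant for all $i<j$.

Suppose first that $A=\diag(\mu,\mu^{-1})$, $\mu\ne\pm1$. Since $f_j$ is constant, so are the diagonal entries of $M_j$ and the product of its off-diagonal entries. Put $\xi=B_{12}C_{21}$ and $\eta=B_{21}C_{12}$. Then $\xi\eta$ is constant. Up to additive constants, $z=\xi+\eta$ and $w=\mu\xi+\mu^{-1}\eta$. It follows that
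$$
B_{22}\,\xi-B_{11}\,\eta\quad\hbox{and}\quad C_{22}\,\xi-C_{11}\,\eta\quad\hbox{are constant.}
$$
All traces are polynomials in the diagonal entries and in the products $(M_k)_{12}(M_l)_{21}$. So we can choose $i<j$ with $(\xi,\eta)$ not constant. If $\eta\equiv0$, then $B_{22}=C_{22}=0$, which gives $\xi\eta=1$, a contradiction. Likewise $\xi\not\equiv0$. So $\xi\eta$ is a non-zero constant, and the displayed conditions force $B$ and $C$ to be antidiagonal. In particular $\xi=-C_{21}/B_{21}=-B_{12}/C_{12}$ is not constant.

Let $M_k$ be any matrix of the tuple which is not antidiagonal. By what was just shown, the products of $(M_k)_{12}$ with $B_{21},C_{21}$ and of $(M_k)_{21}$ with $B_{12},C_{12}$ are constant. Since $\xi$ is not, $M_k$ is diagonal. So the tuple is dihedral, a contradiction.

Suppose next that $A=\pm\left(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\right)$. The sign plays no role, and we take it to be $+$. The entries $(M_j)_{21}=f_j-\tr M_j$ are constant, and by irreducibility they are not all zero. After Hurwitz moves, $B=M_1$ has $B_{21}\neq0$. Conjugating by the centraliser of $A$ we make $B_{11}=0$, and then $B$ is constant. For $C=M_j$, $j>1$, we compute
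$$
bw-xz=2bB_{21}C_{11}-B_{21}^2C_{12}+\mathrm{const}.
$$
So $C_{12}$ is an affine function of $C_{11}$. Then $\det C=1$ is a monic quadratic equation for $C_{11}$ with constant coefficients. Hence all the matrices are constant, again a contradiction.

\medskip\noindent{\it Step 2: all arcs are live, and $H_if_j\not\equiv0$.}
Suppose that in some basis $\alpha_i$ is live and $\alpha_j$ is not. We work near a general point, with $P$ diagonal, so that $A_{12}A_{21}\ne0$. By Lemma \ref{twist}, the function (\ref{flow}) is constant. Hence $C$ is diagonal, with distinct constant eigenvalues. As $a$ and $y$ are constant, so are $A_{11}$ and $A_{22}$. As $\ell_i$ is not constant, (\ref{entries}) gives $A_{11}=A_{22}=0$.

Thus $M_0$ and $M_i$ exchange the eigenlines of $M_j$, and these are the eigenlines of $M_0M_i$. This holds for every live $\alpha_i$ and every non-live $\alpha_j$ of the basis. So all these pairs of lines coincide and the tuple is dihedral, a contradiction. Therefore a basis with one live arc has only live arcs. By Step 1 and Hurwitz moves, all arcs are live.

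If $H_if_j\equiv0$ with $i<j$, then also $H_jf_i\equiv0$. As above, at a general point $C$ commutes with $AB$, and $B$ with $CA$. Then $ABC=CAB=BCA$ commutes with the irreducible pair $(A,B)$, so it is $\pm\ID$. This gives $x=\pm c$, although $\alpha_i$ is live.

\medskip\noindent{\it Step 3: the $df_\alpha$ span $T^*_mX$ at a general point $m$ of $Z$.}
Let a vector of $T_mX$ be killed by all $df_\alpha$. Represent it by variations $\dot M_j$ with $\dot M_0=0$. Irreducible pairs up to conjugation have their three traces as local coordinates. So the variation of $(M_0,M_j)$ is an infinitesimal conjugation, that is, $\dot M_j=h_j[M_0,M_j]$ with $h_j\in\C$. We must show that the $h_j$ are equal.

Suppose $h_i\ne h_j$. Subtracting an infinitesimal conjugation, we have $\dot A=\dot B=0$ and $\dot C=(h_j-h_i)[A,C]$. Hence
$$
\tr\big(P^{-k}AP^k[A,C]\big)=0\qquad\hbox{for all }k\in\Z .
$$
Take $P$ diagonal. The numbers $1,e^{\pm2\ell_i}$ are distinct and $A_{12}A_{21}\ne0$, so $[A,C]$ is diagonal. It is not zero, because $(A,C)$ is irreducible. From $\tr(A[A,C])=\tr(C[A,C])=0$ we get $A_{11}=A_{22}$ and $C_{11}=C_{22}$. Now (\ref{entries}) reads $2b=ax$. Since $m$ is general and $x$ is not constant, $a=b=0$. Exchanging $i$ and $j$ gives $c=0$.

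So $A,B,C$ are antidiagonal. Thus $M_0M_i$ and $M_0M_j$ have the same eigenlines, which $M_0,M_i,M_j$ exchange. If the $h_j$ are not all equal, the pairs with $h_i\neq h_j$ form a connected graph on $\{1,\dots,N-1\}$. Then $m$ is dihedral, a contradiction.

\medskip
By Goldman's formula the $H_\alpha$ span $T_mX$. They are tangent to $Z$, so $Z=X$. Finitely many arcs suffice for spanning, and by Step 2 and Hurwitz moves they lie in a finite connected graph of the required kind.
\end{proof}

\begin{lm}\label{finite}
Let $m\in X$ be non-dihedral, or lie in some $D_J$ with $p_0\in J$. If its $\Gamma$-orbit is finite, so is its braid orbit.
\end{lm}

\begin{proof}
This is clear if the monodromy group is finite. So we may assume that $m$ lies in at most one $D_J$. The group $\Gamma$ is finitely generated, so $m$ is fixed by a characteristic subgroup $\Gamma'$ of finite index. The fixed locus of $\Gamma'$ is algebraic in the traces and is braid invariant.

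A component of positive dimension through $m$ would be transitive, by Theorem \ref{invariant}. It would contain a point, irrational for some $\alpha$, at which $H_\alpha\ne0$. Such a point has an infinite $T_\alpha$-orbit, which is absurd. So $m$ is one of the finitely many isolated points of the fixed locus, and the braid group permutes these.
\end{proof}

\section{Transcendence and classical solutions}

\subsection{Separate algebraicity}

The next lemma is a form of a theorem of Sharipov and Sukhov \cite{SS}. We include a proof of the version that we need.

\begin{lm}\label{separate}
Let $h$ be holomorphic near a point $m$ of a smooth algebraic variety of dimension $d$. Let $(s_i,\pi_i)\in\C\times\C^{d-1}$, $i=1,\dots,d$, be local coordinate systems given by algebraic functions, such that the vectors $\partial/\partial s_i$ are independent at $m$. Suppose that for each $i$ the function $h$ is algebraic in $s_i$ for a non-meagre set of values of $\pi_i$. Then $h$ is algebraic.
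\end{lm}

\begin{proof}
By Baire's theorem there is $D$ such that the Wronskian in $s_i$ of the monomials $s_i^kh^l$, $0\le k,l\le D$, vanishes identically. The existence of such a $D$ means that $h$ is algebraic over the field generated by $s_i$ and the meromorphic germs in $\pi_i$. Let $\mathcal B$ be the ring of holomorphic germs which have this property for every $i$. It contains the algebraic germs and is stable under algebraic vector fields.

Put $S_0=\{m\}$ and $S_i=\pi_i^{-1}(\pi_i(S_{i-1}))$. This is a smooth algebraic germ of dimension $i$. We show by induction that every $h\in\mathcal B$ is algebraic on $S_i$. Choose algebraic coordinates $(s,y)$ on $S_i$ with $S_{i-1}=\{s=0\}$ and $\partial/\partial s=\partial/\partial s_i$. In the expansion $h|_{S_i}=\sum h_k(y)s^k$ the $h_k$ are algebraic, by the induction hypothesis applied to the derivatives of $h$.

The Wronskian still vanishes on $S_i$. So there is a non-trivial relation $\sum a_{kl}(y)s^kh^l=0$ with meromorphic $a_{kl}$. Expanded in $s$, this is a linear system for the $a_{kl}$ whose coefficients are algebraic in $y$. It therefore has a non-zero algebraic solution.
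\end{proof}

\subsection{The transcendence degree}

\begin{prop}\label{propmin}
Let $V\subset\cM$ be an irreducible closed subvariety tangent to $v$. Suppose that the components of its fibres are transitive, of dimension $d$. Then the field $F_0=\C(V)$, with the derivation $v$, satisfies (\ref{minimal}).
\end{prop}

\begin{proof}
Suppose that $e=\td KF_0/K$ satisfies $0<e<d$. In this proof $x,y,w$ denote coordinates, not traces.

\medskip\noindent{\it Step 1: an invariant family of subvarieties.}
Let $\mathcal O$ be the ring of an affine open set of the generic fibre of $V\to U$. The kernel $I$ of $K\otimes_{\C(t)}\mathcal O\to KF_0$ is a differential ideal. Choose a $\C(t)$-basis of $\mathcal O$, and in it a subset $(b_l)$ which is a $K$-basis modulo $I$. Then $I$ is spanned by elements $b_k-\sum_lc_{kl}b_l$, where $b_k$ runs over the rest of the basis. The $c_{kl}$ generate the field of definition $K_0$ of $I$, which is finitely generated over $\C(t)$. Differentiating the spanning elements and reducing modulo $I$ shows that $c_{kl}'\in K_0$. So $K_0$ is a differential field, and $\td K_0F_0/K_0=e$.

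Thus $K_0$ is the function field of a variety $W$ over $U$ with a rational vector field. The field $K_0F_0$ is that of a subvariety $\cY\subset V\times_UW$ tangent to the joint vector field. It dominates $V$, and its general fibres $Y_w$ over $W$ have dimension $e$. The local flow of $v$ carries the $Y_w$ to one another. So the Zariski closure of the set of their $q$-jets is tangent to the prolongation of $v$, and is invariant under holonomy.

Now fix a general $t$, replace $\cY$ by a component of its fibre over $t$, and replace $W$ by the corresponding component. We obtain an irreducible algebraic family $(Y_w)_{w\in W}$ of $e$-dimensional subvarieties which dominates a transitive variety $Z\subset\cM_t$. For each $q\geq0$, let $R^q$ be the closure of the image of the jet map $j^q:\cY\dashrightarrow J^q(Z)$. It is a component of a $\Gamma$-invariant algebraic set, so Lemma \ref{twist} ii) applies to it.

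Let $\cY^\circ$ be the set of smooth points of $\cY$ at which $\cY\to W$ and all the maps $j^q:\cY\dashrightarrow R^q$ are submersions of manifolds. It is a countable intersection of dense Zariski open sets. Fix an arc $\alpha$ of the graph of $Z$, and write $\ell=\ell_\alpha$, $H=H_\alpha$.

\medskip\noindent{\it Step 2: if $(m,w_0)\in\cY^\circ$, $f_\alpha(m)\ne\pm2$ and $H(m)\notin T_mY_{w_0}$, then $\ell$ is algebraic on $Y_{w_0}$ near $m$.}
Choose algebraic local coordinates $(x,y)\in\C^e\times\C^{d-e}$ on $Z$, centred at $m$, in which $Y_w$ is a graph $y=g(x,w)$. The function $g$ is algebraic. For a vector field $\xi=(\xi_x,\xi_y)$, let $Q_\xi(x)$ be the restriction of $\xi_y-g_x\xi_x$ to $Y_{w_0}$. To first order in $\varepsilon$, the flow of $\xi$ moves $Y_{w_0}$ to the graph of $g(\cdot,w_0)+\varepsilon Q_\xi$.

Let $E$ be the span of the germs $\partial g/\partial w_k(\cdot,w_0)$, the $w_k$ being coordinates on $W$. It is a finite-dimensional space of algebraic germs. Since $j^q$ is a submersion, every tangent vector to $R^q$ at $j^q(m,w_0)$ comes from a variation of $w$ and of the base point. So if the prolongation of $\xi$ is tangent to $R^q$, then $Q_\xi$ agrees to order $q$ with an element of $E$. If this holds for every $q$, then $Q_\xi\in E$, because $E$ has finite dimension.

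By Lemma \ref{twist}, both $Q_H$ and $Q_{\ell H}=\ell Q_H$ lie in $E$. Since $Q_H(0)\ne0$, the claim follows.

\medskip\noindent{\it Step 3: $\ell$ is algebraic on $Z$.}
Let $m\in Z$ be general. The planes $T_mY_w$ with $(m,w)\in\cY^\circ$ are Zariski dense in the fibre $R^1_m$. For an arc $\beta$ of the graph, the field $(\ell_\beta-\ell_\beta(m))H_\beta$ vanishes at $m$, with linear part $N_\beta=H_\beta\otimes d\ell_\beta$. Its prolongation is tangent to $R^1$, so $\exp(\C N_\beta)$ preserves each component of $R^1_m$.

By transitivity, a non-zero subspace of $T_mZ$ stable under all the $N_\beta$ contains one $H_\beta$. It then contains the fields of the neighbours of $\beta$, and so it is all of $T_mZ$. Hence the planes in a component of $R^1_m$ span $T_mZ$ and have zero intersection. In particular, those which do not contain $H(m)$ form a dense open subset of the component. We can therefore find points $(m,w_i)\in\cY^\circ$, $i=1,\dots,d$, with $H(m)\notin T_mY_{w_i}$, and vectors $v_i\in T_mY_{w_i}$ which form a basis of $T_mZ$.

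For each $i$, use the coordinates of Step 2 at $(m,w_i)$, chosen so that $v_i$ is the direction of $x_1$ on $Y_{w_i}$. As $\cY\to Z$ is a submersion there, we can choose a smooth algebraic germ $W_i\subset W$ of dimension $d-e$ through $w_i$ such that $(x,w)\in\C^e\times W_i$ are coordinates on $Z$ at $m$. By Step 2, $\ell$ is algebraic in $x$, hence in $x_1$, for general $w\in W_i$. Lemma \ref{separate} now applies.

\medskip\noindent{\it Step 4.}
Let $\beta$ be a neighbour of $\alpha$. A general orbit of the flow of $H_\beta$ lies in the smooth locus of $Z$, and on it $f_\alpha$ is a non-constant function of the form (\ref{flow}). Take $s_0$ real, of large modulus and suitable sign. Along the closed loop $s\in s_0+[0,\pi\ii]$, the function $f_\alpha$ winds once around $[-2,2]$, so $\ell$ changes by $\pm2\pi\ii$. Thus $\ell$ has infinitely many branches on $Z$, contradicting Step 3.
\end{proof}

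\begin{proof}[Proof of Theorem \ref{thmmin}]
An irreducible triple with product $\pm\ID$ is determined by its traces, and $D_J$ is finite when $|J|=2$. As the braid orbit is infinite, $N\ge4$, and $N'\geq4$ in the dihedral case. In particular a pole $u_i$ as in the statement exists, and $d\geq2$.

Take $F_0$ as in Lemma \ref{leaf}, and let $m\in X$ be the monodromy of the leaf. Then $F_0=\C(V)$, where $V$ is the Zariski closure of the leaf. By Lemma \ref{finite} the $\Gamma$-orbit of $m$ is infinite. So the components of the fibres of $V$ are invariant varieties. If $m$ is not dihedral, they fall under Theorem \ref{invariant} a). If $m\in D_J$, they lie in $D_J$ by Section 2.4, and they fall under Theorem \ref{invariant} b). In both cases they are transitive of dimension $d$, and Proposition \ref{propmin} applies.
\end{proof}

\subsection{Classical solutions}

The passage from (\ref{minimal}) to non-classicality is a standard argument (compare \cite{Um,NP}).

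\begin{lm}\label{tower}
The field $F_0$ of Theorem \ref{thmmin} lies in no tower as in Definition \ref{classic}, even if steps of any transcendence degree less than $d$ are allowed.
\end{lm}

\begin{proof}
Suppose $F_0\subset L_q$. By (\ref{minimal}) there is $j$ such that $\td L_jF_0/L_j=d$ and $F_0$ is algebraic over $L_{j+1}$. This step has transcendence degree at least $d\geq2$, so it is of type ii) or iii). Thus $L_{j+1}=L_j(g)$, where $g$ is a point of a general linear group or of an abelian variety $G$, whose logarithmic derivative is defined over $L_j$.

Let $\tilde g$ be a generic point of $G$ over $L_q$. Extend the derivation by giving $\tilde g$ the same logarithmic derivative as $g$. Over the differential field $K=L_j(\tilde g)$, the field $F_0$ still has transcendence degree $d$. The coordinates of $\tilde g^{-1}g$ are constants, and $F_0$ is algebraic over $K(\tilde g^{-1}g)$. Adjoining these constants one at a time, we meet a differential field over which $F_0$ has transcendence degree $d-1$. This contradicts (\ref{minimal}).
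\end{proof}

\begin{proof}[Proof of Theorem \ref{thmclass}]
If the monodromy is irreducible and the braid orbit is infinite, the solution is not classical by Lemma \ref{tower}. If the monodromy is reducible, the solution is classical by \cite[Theorem 6]{Maz}. There remains the case of irreducible monodromy with finite orbit. It can be extracted from \cite{Cou,Maz}, but we give the argument.

Let $t=u_i$ vary in the complement $U$ of all the other poles. Let $U'\to U$ be the finite covering given by the stabiliser of the monodromy. Since $\pi_1(U')$ is free, the monodromy representation extends to the complement of the polar sections in $\PP^1\times U'$. By Deligne's theorem \cite{Del} it comes from an algebraic flat logarithmic connection $(E,\nabla)$ on $\PP^1\times U'$.

Suppose that all poles are essential. Then $(E,\nabla)$ shows that the leaf is algebraic. By Lemma \ref{leaf} the solution is algebraic in each variable separately, and by Lemma \ref{separate} it is algebraic. This proves the second assertion of the theorem.

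In general, for $t$ near a point $t_0$, there is a horizontal isomorphism $G$ from $(E,\nabla)$ to $d-\sum\cA_k\,d\log(\lambda-u_k)$ away from the poles. It is rational in $\lambda$, with poles of bounded order. Near a pole, use the parameter $\zeta=\lambda-u_k$ or $1/\lambda$ and an algebraic frame of $E$. The $dt$-components of both connections are holomorphic in $(\zeta,t)$. Parallel transport at fixed $\zeta$ gives
$$
G(\zeta,t)=\Psi_1(\zeta,t)\,G(\zeta,t_0)\,\Psi(\zeta,t)^{-1},
$$
with $\Psi_1,\Psi$ holomorphic and invertible. The Taylor coefficients of $\Psi$ in $\zeta$ solve linear differential systems with algebraic coefficients, so they are classical.

Consider the maps $\tilde G$, rational in $\lambda$ and with the same bounds on poles as $G$, for which $\tilde G\,\Psi\,G(\zeta,t_0)^{-1}$ is holomorphic at each pole. This is a finite system of linear equations with classical coefficients. It says that $\tilde GG^{-1}$ has no pole in $\lambda$, that is, $\tilde G=D(t)G$. So there is a classical solution with $D$ invertible. It carries $\nabla$ to the system with residues $D\cA_kD^{-1}$, which are therefore classical. Diagonalising the residue at infinity shows that $(\nu,\rho)$ is classical.
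\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
The four hypotheses exclude, in order, smaller, dihedral, finite and reducible monodromy. So the monodromy group is Zariski dense in $SL_2$, with at least seven essential poles. Bronstein and Maret \cite{BM} prove that a Zariski dense tuple with finite braid orbit has at most six matrices different from $\pm\ID$. Theorem \ref{thmclass} concludes.
\end{proof}

\section{Algebraic relations between solutions}

In this section $N=n+3\ge5$. Then $\dim D_J\le N-2<\dim X$, so Theorem \ref{invariant} a) applies to $X$ itself, whichever pole is taken as $p_0$.

\begin{lm}\label{expansion}
For $i\ne j$, the functions $x$ and $w$ are functionally independent on $X$. On a general orbit of the flow of $H_i$ we have $y_+y_-\ne0$, and as $s\to+\infty$ every branch of $\ell_j$ satisfies
$$
\pm\ell_j=2s+\mathrm{const}+\gamma e^{-2\delta s}+O(e^{-2(\delta+1)s}),\qquad\gamma\ne0 .
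$$
Here $\delta=2$ if $a=b=0$, and $\delta=1$ otherwise. In particular $\ell_j$ is not an affine function of $s$.
\end{lm}

\begin{proof}
To see that $w$ is not constant we may assume, after Hurwitz moves, that $w=\tr M_0M_1M_2$. At a general point the pairs $(M_0,M_1)$ and $(M_3,M_4)$ are irreducible, since the traces of their products are not constant. If $w$ were constant, Goldman's formula would then give $M_0M_1M_2=\pm\ID$, and $f_1$ would be constant. So $w$ is not constant. As $H_jw=0$ and $H_jx\not\equiv0$, the two functions are independent.

By (\ref{coeff}), $y_+y_-$ is not constant, and $y_0\equiv0$ exactly when $a=b=0$. Solving $2\cosh\ell_j=y(s)$ gives the expansion, with $\gamma=y_0/y_+$ if $y_0\ne0$, and $\gamma=(y_+y_--1)/y_+^2$ if $y_0=0$.
\end{proof}

Suppose that Theorem \ref{thmind} fails, and take $k$ minimal. The braid orbits are infinite by Theorem \ref{thmclass}. By Theorem \ref{thmmin}, $k\geq2$ and each solution is algebraic over the others. Take the Zariski closure of the joint leaf in the fibre product of the $k$ moduli spaces. Let $Z\subset X^{(1)}\times\dots\times X^{(k)}$ be a component of a general fibre which contains the given monodromies. It is stable under a subgroup of finite index of $\Gamma$. Its projection to the product of any $k-1$ factors is dominant and generically finite.

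\begin{lm}\label{linear}
Let $\alpha$ be an arc. Near a general point of $Z$ there are non-zero rational numbers $r_{\alpha,1},\dots,r_{\alpha,k-1}$ such that
$$
\ell_\alpha^{(k)}=\sum_{l<k}r_{\alpha,l}\,\ell_\alpha^{(l)}+\mathrm{const},
$$
and the fields $H_\alpha^{(l)}+r_{\alpha,l}H_\alpha^{(k)}$ are tangent to $Z$.
\end{lm}

\begin{proof}
Let $\pi$ be the projection of $Z$ to the first $k-1$ factors. Let $O$ be the set of points near which $\pi$ is a finite unramified covering. It is open and contains a dense Zariski open set. It is stable under a power $T$ of $T_\alpha$ which preserves $Z$.

Take a second arc $\beta$ in a basis with $\alpha$. As in Lemma \ref{twist}, each factor contains a piece of real hypersurface on which $\ell_\alpha$ is imaginary. A holomorphic function which vanishes on an open part of a product of real hypersurfaces is zero. So there is a ball $\Omega\subset\pi^{-1}(O)$ in which
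$$
\Sigma=\{\mathrm{Re}\,\ell_\alpha^{(1)}=\dots=\mathrm{Re}\,\ell_\alpha^{(k-1)}=0\}
$$
is a non-empty open part of such a product, and on which $f_\alpha\ne\pm2$ and $y_+y_-\ne0$ in all $k$ factors.

Let $m\in\Sigma$ be such that $\pi\ii,\ell_\alpha^{(1)},\dots,\ell_\alpha^{(k-1)}$ are independent over $\Q$ at $m$. These points are residual in $\Sigma$. The closure of the $T$-orbit of $\pi(m)$ is a compact torus in which every orbit is dense. It therefore lies in $O$, and the orbit of $m$ is relatively compact. Formula (\ref{flow}) for $f_\beta^{(k)}$ then shows that $\ell_\alpha^{(k)}(m)$ is imaginary.

If $\ell_\alpha^{(k)}(m)$ were not a rational combination of $\pi\ii$ and the other $\ell_\alpha^{(l)}(m)$, Kronecker's theorem would put a whole circle in a fibre of $\pi$ over $O$. So it is such a combination. By Baire's theorem one and the same relation holds on an open part of $\Sigma$, hence on $\Omega$.

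The orbit closure of $m$ then contains its translates by the real subtorus $s_k=\sum r_{\alpha,l}s_l$ of the flows. This gives the tangency at the points $m$, hence on $\Omega$. Both statements spread to general points of $Z$ by analytic continuation. No $r_{\alpha,l}$ vanishes, because $Z$ dominates any $k-1$ factors.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmind}]
Let $\alpha,\beta$ be distinct arcs of a basis. Applying the field $H_\alpha^{(1)}+r_{\alpha,1}H_\alpha^{(k)}$ to the relation for $\beta$ gives
$$
r_{\alpha,1}(H_\alpha\ell_\beta)^{(k)}=r_{\beta,1}(H_\alpha\ell_\beta)^{(1)}.
$$
If $k\ge3$, then $Z$ dominates $X^{(1)}\times X^{(k)}$, so both sides are constant. This contradicts Lemma \ref{expansion}. Hence $k=2$.

We mark the second factor by a prime and work near a general point of $Z$. Choose branches so that $\ell_j'=r_j\ell_j+\mathrm{const}$ with $r_j>0$. For the flow of $\alpha_i$, the curve $(\varphi_s(m),\varphi'_{r_is}(m'))$, $s\in\C$, lies in $Z$. Continue the relation for $\ell_j$ along it and compare the expansions of Lemma \ref{expansion}. We find $r_i=r_j$ and $\delta=r_i\delta'$. So all $r_j$ have a common value $r$. After exchanging the factors if necessary, $r=1$ or $r=2$.

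Write $e^{\ell_j'}=\epsilon_je^{r\ell_j}$. If $\epsilon_j\ne\pm1$, then $e^{r\ell_j}$ and $e^{-r\ell_j}$ are linear combinations of $f_j'$ and $\cosh r\ell_j$. Along the above curve both are then Laurent polynomials in $e^{2s}$, hence monomials. This contradicts Lemma \ref{expansion}, so $\epsilon_j=\pm1$. From now on we do not use the product relation, and we may change the signs of the $M_j'$. We arrange that
$$
f_j'=f_j\quad\hbox{if } r=1,\qquad\qquad f_j'=2-f_j^2\quad\hbox{if } r=2 .
$$

We shall compare the coefficients (\ref{coeff}) in the two factors, using two observations. First, the field $H_j+rH_j'$ moves $x$ and fixes $w$ and $w'$. So the resulting identities hold with $x$ as an indeterminate. Second, the roots of $\Delta(a,b,\cdot)$ are constant on $Z$, whereas neither root of $\Delta(c,w,\cdot)$ is, since $w$ is not constant.

\medskip\noindent{\it The case $r=1$.}
Here $y_0'=y_0$ and $y_\pm'=y_\pm$. By the two observations, $\Delta(c,w,\cdot)=\Delta(c',w',\cdot)$. So $cw=c'w'$ and $c^2+w^2=c'^2+w'^2$. As $w$ is not constant, $(c',w')=\epsilon(c,w)$ with $\epsilon=\pm1$. Exchanging $i$ and $j$ gives $b'=\epsilon b$, and then $y_0'=y_0$ gives $a'=\epsilon a$.

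By (\ref{entries}), in frames that diagonalise $P$ and $P'$, the matrices $A$ and $\epsilon A'$ have the same diagonal, and so do $C$ and $\epsilon C'$. A diagonal conjugation makes $A=\epsilon A'$, and then $y_\pm'=y_\pm$ gives $C=\epsilon C'$. Thus for all $i\neq j$ the triple $(M_0,M_i,M_j)$ is conjugate to $\epsilon_{ij}(M_0',M_i',M_j')$, with $\epsilon_{ij}=\pm1$.

Suppose that $(\tau_0,\tau_i)\ne(0,0)$ for some $i$. Then $\epsilon_{ij}$ does not depend on $j$. Neither does the conjugation, since $(M_0,M_i)$ is irreducible. So the two tuples are projectively conjugate.

Suppose instead that all $\tau_j$ vanish. The matrices of each tuple then span $\mathfrak{sl}_2$, as the tuples are irreducible and not dihedral. They have the same Gram matrix $(\tr M_iM_j)$. So they differ by an element of $O_3=\pm PGL_2$, and again they are projectively conjugate.

Projective conjugacy is a closed analytic condition, so it holds on all of $Z$. This contradicts the hypothesis on the given monodromies.

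\medskip\noindent{\it The case $r=2$.}
Here $\delta=2$ for all $i\neq j$, so all $\tau_j$ vanish and $y_0=0$. From $y'=2-y^2$ we get $y_+'y_-'=(y_+y_-)^2$. With $x'=2-x^2$, formula (\ref{coeff}) turns this into
$$
\Delta(a',b',x')\,\Delta(c',w',x')=(x'-2)^2(x'+2-w^2)^2 .
$$
Comparing constant roots gives $a'=b'=\pm2$. So the first solution has all parameters in $\frac12+\Z$ and the second has all parameters in $\Z$. It remains to show that $N=5$.

Changing all signs if necessary, we have $\tr M_j'=2$ for every $j$. The other roots then give $w'=w^2-2$. Write $M_j'=\ID+\langle v_j,\cdot\rangle v_j$, where $\langle\,,\rangle$ is the symplectic form of $\C^2$. Then $\tr M_i'M_j'=2-\langle v_i,v_j\rangle^2$, so we can choose the signs of the $v_j$ with $\langle v_0,v_j\rangle=f_j$.

Fix $0<i<j$ and put $\omega=\langle v_i,v_j\rangle$. Direct multiplication, and the Fricke relation for three traceless matrices, give
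$$
w'=2-x^2-y^2-\omega^2-xy\omega,\qquad w^2=4-x^2-y^2-z^2-xyz .
$$
Hence $(\omega-z)(\omega+z+xy)=0$. Next, the relation $y'=2-y^2$ persists along the flow up to time $s=\ell_i$, which is the Dehn twist in both factors. By (\ref{fricke}) it becomes $(y+x\omega)^2=(y+xz)^2$. If $\omega\ne z$, the two equations give $x^2y=2y$, which fails at a general point. So $\langle v_i,v_j\rangle=\tr M_iM_j$ for all $0\le i<j$.

The $N\times N$ matrix with entries $\tr M_iM_j+\langle v_i,v_j\rangle$ is therefore upper triangular, with $-2$ on the diagonal. It is also the sum of a matrix of rank at most $3$ and one of rank at most $2$. Hence $N=5$, and we are in the excluded case.
\end{proof}

\begin{rmk}\label{exception}
The excluded case does produce relations. Take a non-algebraic solution of $\cG_2$ with half-integer parameters and irreducible non-dihedral monodromy, and move its five poles $p_j$ to the finite plane. The adjoint system, twisted by $\prod(\lambda-p_j)^{1/2}$, is irreducible of rank $3$. Its local monodromies are five reflections, and $-\ID$ at infinity. Katz's middle convolution with parameter $-1$ \cite{Ka,DR} turns it into an irreducible system of rank $5-3=2$, with five non-trivial unipotent matrices and $-\ID$ at infinity. A twist removes the last pole.

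Middle convolution is invertible, algebraic on connections and compatible with braids. So we obtain a leaf with integer parameters and infinite braid orbit which is algebraic over the first solution. By Theorem \ref{invariant} and Lemma \ref{finite} it is Zariski dense. Hence it meets the chart $(\nu,\rho)$ and gives a solution of $\cG_2$.
\end{rmk}

\begin{thebibliography}{99}

\bibitem{BFM} Y. Bouilly, G. Faraco and A. Maret, Mapping class group orbit closures for Deroin--Tholozan representations, arXiv:2411.10269.

\bibitem{BM} S. Bronstein and A. Maret, Tykhyy's conjecture on finite mapping class group orbits, arXiv:2409.04379.

\bibitem{CL} S. Cantat and F. Loray, Dynamics on character varieties and Malgrange irreducibility of Painlev\'e VI equation, {\it Ann. Inst. Fourier} 59 (2009), 2927--2978.

\bibitem{Cas} G. Casale, Le groupo\"\i de de Galois de $P_1$ et son irr\'eductibilit\'e, {\it Comment. Math. Helv.} 83 (2008), 471--519.

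\bibitem{CoL} S. Coccia and D. Litt, Density of integral points in the Betti moduli of quasi-projective varieties, arXiv:2507.00167.

\bibitem{Cou} G. Cousin, Algebraic isomonodromic deformations of logarithmic connections on the Riemann sphere and finite braid group orbits on character varieties, {\it Math. Ann.} 367 (2017), 965--1005.

\bibitem{Del} P. Deligne, {\it \'Equations diff\'erentielles \`a points singuliers r\'eguliers}, Lecture Notes in Math. 163, Springer, 1970.

\bibitem{DR} M. Dettweiler and S. Reiter, Middle convolution of Fuchsian systems and the construction of rigid differential systems, {\it J. Algebra} 318 (2007), 1--24.

\bibitem{FM} B. Farb and D. Margalit, {\it A primer on mapping class groups}, Princeton Univ. Press, 2012.

\bibitem{FN} J. Freitag and J. Nagloo, Algebraic relations between solutions of Painlev\'e equations, arXiv:1710.03304.

\bibitem{Go} W. Goldman, Invariant functions on Lie groups and Hamiltonian flows of surface group representations, {\it Invent. Math.} 85 (1986), 263--302.

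\bibitem{GX} W. Goldman and E. Xia, Ergodicity of mapping class group actions on $SU(2)$-character varieties, in {\it Geometry, rigidity, and group actions}, Univ. Chicago Press, 2011.

\bibitem{GT} A. S. Golsefidy and N. Tamam, Closure of orbits of the pure mapping class groups in the character variety, {\it Proc. Natl. Acad. Sci. USA} 122 (2025).

\bibitem{GHJW} K. Guruprasad, J. Huebschmann, L. Jeffrey and A. Weinstein, Group systems, groupoids, and moduli spaces of parabolic bundles, {\it Duke Math. J.} 89 (1997), 377--412.

\bibitem{Hr} E. Hrushovski, The Mordell--Lang conjecture for function fields, {\it J. Amer. Math. Soc.} 9 (1996), 667--690.

\bibitem{In} M. Inaba, Moduli of parabolic connections on a curve and Riemann--Hilbert correspondence, {\it J. Algebraic Geom.} 22 (2013), 407--480; arXiv:math/0602004.

\bibitem{IIS} M. Inaba, K. Iwasaki and M.-H. Saito, Moduli of stable parabolic connections, Riemann--Hilbert correspondence and geometry of Painlev\'e equation of type VI, I, {\it Publ. RIMS} 42 (2006), 987--1089.

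\bibitem{IKSY} K. Iwasaki, H. Kimura, S. Shimomura and M. Yoshida, {\it From Gauss to Painlev\'e}, Vieweg, 1991.

\bibitem{Ka} N. Katz, {\it Rigid local systems}, Princeton Univ. Press, 1996.

\bibitem{LLL} Y. H. J. Lam, A. Landesman and D. Litt, Finite braid group orbits on $SL_2$-character varieties, arXiv:2308.01376.

\bibitem{Mal} B. Malgrange, Le groupo\"\i de de Galois d'un feuilletage, {\it Monogr. Enseign. Math.} 38 (2001), 465--501.

\bibitem{Maz} M. Mazzocco, The geometry of the classical solutions of the Garnier systems, {\it Int. Math. Res. Not.} 2002, no. 12, 613--646. Statements are numbered as in the arXiv version.

\bibitem{NP} J. Nagloo and A. Pillay, On algebraic relations between solutions of a generic Painlev\'e equation, {\it J. Reine Angew. Math.} 726 (2017), 1--27.

\bibitem{OK} K. Okamoto and H. Kimura, On particular solutions of the Garnier systems and the hypergeometric functions of several variables, {\it Quart. J. Math.} 37 (1986), 61--80.

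\bibitem{SS} R. Sharipov and A. Sukhov, On CR-mappings between algebraic Cauchy--Riemann manifolds and separate algebraicity for holomorphic functions, {\it Trans. Amer. Math. Soc.} 348 (1996), 767--780.

\bibitem{Um} H. Umemura, Second proof of the irreducibility of the first differential equation of Painlev\'e, {\it Nagoya Math. J.} 117 (1990), 125--171.

\bibitem{Wat} H. Watanabe, Birational canonical transformations and classical solutions of the sixth Painlev\'e equation, {\it Ann. Scuola Norm. Sup. Pisa} 27 (1998), 379--425.

\end{thebibliography}
\end{document}
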